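# Non-stationary phase on jet spaces: Igusa's exponential sums and μ-constant families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Igusa's conjecture predicts that the exponential sums modulo $p^m$ of a polynomial of degree $d$ decay with exponent $(n-s)/d$. The best known exponent is $(n-s)/(2d-2)$. For all large primes we obtain $(n-s)/(d+\log(d-1))$, which is asymptotically optimal in $d$. The proof rests on a non-stationary phase principle for jet spaces, obtained by solving a nonlinear $\bar\partial$-equation. The same method shows that the Hodge and topological zeta functions are constant in μ-constant families. We also prove uniform estimates for archimedean oscillatory integrals in all dimensions, with the optimal exponent over $\mathbb C$.

## 1. Results

Barlet [Ba] studied the singular terms of the fibre integrals $c\mapsto\int_{f=c}\varphi$ and their behaviour under Thom–Sebastiani sums. A basic question about fibre integrals, over any local field, is how singular they can be. Equivalently, one asks how fast their Fourier transforms decay, and how uniformly.

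### Exponential sums

Let $f\in\mathbb Z[x_1,\dots,x_n]$ have degree $d\ge2$ and top-degree form $f_d$. Let $s=\dim\{x\in\mathbb C^n:\nabla f_d(x)=0\}$. With $\mathbf e(x)=e^{2\pi ix}$, the Fourier transform of the $p$-adic fibre integral of $f$ is
$$S_f(u/p^m)=p^{-mn}\sum_{x\bmod p^m}\mathbf e\big(uf(x)/p^m\big),\qquad p\nmid u .$$
Igusa's conjecture, in the form given by Cluckers and Nguyen [CN], asserts that $|S_f|\le Cm^np^{-m(n-s)/d}$. Diagonal forms show that this exponent cannot be improved.

The conjecture is known when $(n-s)/d\le1$ or $n\le4$ [CMN, CN], and for special classes of polynomials (see [NY]). It is open even for fixed $p$ and $s=0$. The best general exponent is Nguyen's $(n-s)/(2d-2)$ [Ng]; see the survey [Cl, §1.1].

**Theorem A.** *Put $D=d+\log(d-1)$ and $\gamma_m=\max\{1,\ \frac mD-\frac1{d-1}\}$. There is $C=C(f)$ such that for all primes $p>C$, all $m\ge2$ and all $u$ prime to $p$,*
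$$|S_f(u/p^m)|\le C\,m^C\,p^{-(n-s)\gamma_m}.$$

For each large prime the decay exponent is therefore at least $(n-s)/D$. This improves on $(n-s)/(2d-2)$ for every $d\ge3$. Moreover
$$\gamma_m\ge\frac{d-1}{d}\cdot\frac mD\ge\frac m{d+2+\log(d-1)},$$
which gives a bound uniform in both $p$ and $m$. The first of these inequalities improves Nguyen's uniform exponent for $d\ge5$. For $m=1$ the Deligne–Katz bound has the stronger exponent $(n-s)/2$.

Theorem A does not prove the full conjecture: the term $\log(d-1)$ remains, and finitely many primes are excluded. It does reduce the ratio of the conjectured to the proved exponent from $2-o(1)$ to $1+o(1)$ as $d\to\infty$.

### Zeta functions in μ-constant families

For a germ $f:(\mathbb C^n,0)\to(\mathbb C,0)$ consider the contact loci
$$\mathcal X_m(f)=\{b\in(t\mathbb C[t]/t^{m+1})^n:\ \operatorname{ord}_tf(b(t))=m\}.$$
Their Hodge–Deligne polynomials define the local Hodge zeta function, which specializes to the topological zeta function [DL].

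**Theorem B.** *In a holomorphic family of isolated hypersurface singularities with constant Milnor number, over a connected base, the Hodge–Deligne polynomial of every $\mathcal X_m$ is constant. Hence the local Hodge and topological zeta functions are constant.*

This was known for families with a simultaneous embedded resolution, such as plane curves and Newton non-degenerate families [LMS]. It cannot follow from constancy of the topological type, because the topological zeta function is not a topological invariant [ACLM].

The multiplicity of $f$ is the least $m$ with $\mathcal X_m\ne\emptyset$. So Theorem B contains the theorem of Fernández de Bobadilla and Pełka [FP] that μ-constant families are equimultiple. Our proof uses neither their theorem nor Floer homology.

### Archimedean fields

The minimal exponent $\alpha(f)$ of a singular analytic germ is the negative of the largest root of its reduced Bernstein–Sato polynomial.

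**Theorem C.** *Let $F(x,u)$ be real analytic near $0\in\mathbb R^n\times\mathbb R^N$. Suppose $f=F(\cdot,0)$ is non-constant, with $f(0)=0$ and $df(0)=0$. For every $\varepsilon>0$ there is a neighbourhood $V\times U$ of $0$ such that, for $\varphi\in C_c^\infty(V)$,*
$$\sup_{u\in U}\Big|\int e^{i\lambda F(x,u)}\varphi(x)\,dx\Big|=O(\lambda^{-\alpha(f)+\varepsilon})\qquad(\lambda\to+\infty).$$
*For holomorphic $F$, the integrals $\int_{\mathbb C^n}e^{i\operatorname{Re}(\lambda F)}\varphi$ with $\lambda\in\mathbb C$ are uniformly $O(|\lambda|^{-2\alpha(f)+\varepsilon})$.*

The complex integrals are the Fourier transforms of Barlet's fibre integrals. By [DLY, Theorem 1.1], the exponent $2\alpha(f)$ is optimal already for $u=0$.

Arnold conjectured that the decay exponent of a phase holds uniformly under deformation (see [AGV]). Over $\mathbb R$ this is true for simple singularities [Du] and for $n=2$ [Ka], and false in general [Va]. Theorem C proves it over $\mathbb C$. Demailly and Kollár [DK] proved the analogue for sublevel sets, which detects only $\min(\alpha(f),1)$.

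### Origin of the method

The construction in §§2–3 is modelled on continuation maps in Floer theory. It was suggested by the conjectural relation between contact loci and Floer homology [BBLN]. The monomial count in §4 is in the spirit of [dFEM]. Passing through $\mathbb F_p((t))$ follows [Ng].

Homology has rational coefficients throughout.

## 2. Deformation by fixed points

Fix a smooth $\chi:\mathbb C\to[0,1]$ equal to $1$ on $|t|\le1$ and to $0$ on $|t|\ge2$, and put $\chi_r(t)=\chi(t/r)$. Let $E_r$ be the Banach space of continuous maps from $\mathcal A_r=\{r\le|t|\le2r\}$ to $\mathbb C^n$. For $\xi\in E_r$ put
$$\mathcal C\xi(t)=\frac1\pi\int_{\mathcal A_r}\frac{\xi(z)\,\bar\partial\chi_r(z)}{t-z}\,d^2z .$$
We use the following standard properties of the Cauchy transform.

- The map $\mathcal C\xi$ is continuous on $\mathbb C$, lies in $W^{1,p}_{\rm loc}$ for all $p<\infty$, and satisfies $\bar\partial\,\mathcal C\xi=\xi\,\bar\partial\chi_r$. In particular it is holomorphic on $|t|<r$.
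- The operator $\xi\mapsto\mathcal C\xi|_{\mathcal A_r}$ is compact on $E_r$.
- By scaling, there is $C_0$ independent of $r$ with
$$|\mathcal C\xi(t)|\le C_0\|\xi\|\min(1,r/|t|).\tag{1}$$

Our nonlinear equations need not have unique solutions. The next lemma shows that they still act as homotopies on homology.

**Lemma 1.** *Let $Y'\subset Y$ and $V'\subset V$ be open in $\mathbb R^N$, with $\overline V\subset Y$ compact and $\overline{V'}\subset Y'$. Let $E$ be a Banach space, and let*
$$A:\overline V\times[0,1]\times E\to E,\qquad q:\overline V\times[0,1]\times E\to\mathbb R^N$$
*be continuous. Assume that $A$ has relatively compact image and that $q(b,0,0)=b$. Suppose that at every solution of $h=\theta A(b,\theta,h)$ we have $q\in Y$, and that $q\in Y'$ if moreover $b\in\overline{V'}$ or $\theta=1$. Then $H_*(V,V')\to H_*(Y,Y')$ is zero.*

*Proof.* A sequence along which $h-\theta A\to0$ has a subsequence converging to a solution. Hence, for some $\varepsilon>0$, the conditions on $q$ hold whenever $\|h-\theta A\|\le\varepsilon$.

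Schauder projection and smoothing give a finite-dimensional subspace $E'\subset E$ and a bounded smooth map $A':V\times[0,1]\times E'\to E'$ with $\|A'-A\|\le\varepsilon/2$. Choose a smooth $\theta:\mathbb R\to[0,1]$ equal to $0$ for $\tau\le0$ and to $1$ for $\tau\ge1$. For $v\in E'$ let
$$\Sigma=\{(b,\tau,h)\in V\times\mathbb R\times E':\ h=\theta(\tau)\,(A'(b,\theta(\tau),h)+v)\}.$$
Where $\theta=0$, the $h$-derivative of the equation is the identity. Where $\theta>0$, the equation is regular for almost every $v$, by Sard's theorem. Fix such a $v$ with $\|v\|\le\varepsilon/2$.

Then $\Sigma$ is an oriented manifold of dimension $N+1$, and $q$ maps it to $Y$. The projection $\pi:\Sigma\to V\times\mathbb R$ is proper, and it is a diffeomorphism over $\tau<0$.

For an open pair $(O,O')$ in $V\times\mathbb R$, Poincaré duality gives $H_i(O,O')=H_c^{N+1-i}(O\setminus O')$. Proper pull-back therefore defines maps
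$$\pi^!:H_*(O,O')\to H_*(\pi^{-1}O,\pi^{-1}O')$$
compatible with inclusions of pairs. Consider
$$q_*\pi^!:H_*(V,V')=H_*(V\times\mathbb R,V'\times\mathbb R)\to H_*(Y,Y').$$
Computed over $\tau<0$, this is the inclusion map up to sign. Computed over $\tau>1$, it factors through $H_*(Y',Y')=0$. ∎

Every class in $H_*(Y,Y')$ comes from some pair $(V,V')$ as in the lemma.

**Lemma 2.** *Let $\Phi:Y\to U$ be a continuous semialgebraic map from a semialgebraic complex manifold to a disc or to $\mathbb C$. If $H_*(Y,\Phi^{-1}U')=0$ for every open disc $U'\subset U$, then the sheaves $R^i\Phi_!\mathbb Q$ are constant.*

*Proof.* The restriction maps $H^*(Y)\to H^*(\Phi^{-1}U')$ are isomorphisms, so $R\Phi_*\mathbb Q$ is a constant complex. The constructible complex $R\Phi_!\mathbb Q$ is its Verdier dual up to a shift. ∎

## 3. Non-stationary phase on jet spaces

Let $g\in\mathbb C[x_1,\dots,x_n,t]$, let $1\le k<m$, and let $a\in\mathbb C[t]^n$ have degree $<k$. Let $J_a$ be the affine space of all $b\in\mathbb C[t]^n$ of degree $<m$ with $b\equiv a\bmod t^k$. Define
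$$\Phi_a:J_a\to\mathbb C,\qquad \Phi_a(b)=\text{the coefficient of }t^{m-1}\text{ in }g(b(t),t).$$
Call $a$ *stationary* if some $R^i\Phi_{a!}\mathbb Q$ is not constant. Gradients are taken in $x$.

**Proposition 3.** *Let $k-1<\kappa<k$ and $\ell<m-1-\kappa$. Suppose that for all sufficiently small $t\ne0$,*
$$|x-a(t)|\le|t|^\kappa\ \Longrightarrow\ |\nabla g(x,t)|\ge|t|^\ell.\tag{2}$$
*Then $a$ is not stationary.*

Arguments based on Hensel's lemma need the gradient to dominate the higher derivatives. Here no such condition is imposed.

*Proof.* Write $\Phi=\Phi_a$. Let $U'\subset\mathbb C$ be a disc with centre $c$. Put $Y=J_a$ and $Y'=\Phi^{-1}U'$, and let $(V,V')$ be as in Lemma 1. By Lemma 2 it suffices to construct $A$ and $q$ satisfying the hypotheses of Lemma 1. All estimates below are uniform as $r\to0$.

Put $R=r^{\kappa-k}/4$, and let $h\mapsto\hat h$ be the radial retraction of $E_r$ onto its ball of radius $R$. For small $r$, $b\in\overline V$ and $t\in\mathcal A_r$,
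$$|b(t)+t^k\hat h(t)-a(t)|\le O(|t|^k)+\tfrac12|t|^\kappa\le|t|^\kappa .$$
By (2) we may therefore define $\xi=\xi_{b,h}\in E_r$ by
$$\xi(t)=t^{m-1-k}\,\frac{\overline{\nabla g}}{|\nabla g|^2}\big(b(t)+t^k\hat h(t),\,t\big).$$
It satisfies $\|\xi\|=O(r^{m-1-k-\ell})=o(R)$. Put
$$L=c-\Phi(b),\qquad A=L\,\mathcal C\xi|_{\mathcal A_r},\qquad x(t)=b(t)+\theta L\,t^k\,\mathcal C\xi(t).$$
Let $q\in J_a$ be the Taylor polynomial of degree $<m$ of $x$ at $0$. Both $A$ and $q$ are continuous, $A$ has relatively compact image, and $q=b$ when $\theta=0$. By (1), $\|A\|\le R$ for small $r$.

Suppose $h=\theta A$. Then $\hat h=h$ and $x=b+t^kh$ on $\mathcal A_r$. The chain rule gives
$$\bar\partial\,[g(x(t),t)]=\theta L\,t^k\,(\nabla g\cdot\xi)\,\bar\partial\chi_r=\theta L\,t^{m-1}\,\bar\partial\chi_r .$$
So $G(t)=g(x(t),t)-\theta L\,t^{m-1}\chi_r(t)$ is entire, by Weyl's lemma.

We compute the coefficient of $t^{m-1}$ in $G$ in two ways. Expanding near $0$ gives $\Phi(q)-\theta L$. On $|t|=1$, estimate (1) gives $x-b=O(r^{\kappa-k+1})=o(1)$, so Cauchy's formula gives $\Phi(b)+o(1)$. Thus
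$$\Phi(q)=(1-\theta)\Phi(b)+\theta c+o(1).$$
The set $\Phi(\overline{V'})$ is compact in the convex open set $U'$. Hence, for small $r$, we have $q\in Y'$ whenever $b\in\overline{V'}$ or $\theta=1$. ∎

## 4. Stationary jets are rare

**Proposition 4.** *Suppose $g$ has coefficients in a countable field $K\subset\mathbb C$. Suppose $g(x,0)$ has degree $d\ge2$ and its top-degree form has no critical point other than $0$. If $a$ is stationary, then the field $K(a)$ generated by its coefficients satisfies*
$$nk-\operatorname{trdeg}_KK(a)\ \ge\ n\max\Big\{1,\ \min\Big(\frac{m-k}{d-1},\ \frac k{1+\log(d-1)}\Big)\Big\}.$$

*Proof.* **Step 1: an almost critical Puiseux arc.** Fix a rational $\ell\in(0,m-k)$, and then a rational $\kappa\in(k-1,k)$ with $\ell<m-1-\kappa$. By Proposition 3, the semialgebraic set where (2) fails accumulates at $(a(0),0)$. The curve selection lemma gives a real analytic arc in this set. Regard its components as complex power series and reparametrize by $t$. We obtain $y\in\mathcal O^n$, where $\mathcal O=\mathbb C[[t^{1/N}]]$ and $N\ell\in\mathbb Z$, with
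$$\operatorname{ord}(y-a)>k-1,\qquad\operatorname{ord}\nabla g(y,t)\ge\ell .$$

Choose $z_1,\dots,z_n\in\mathbb C$ algebraically independent over the field generated by $K$ and the coefficients of $y$. Put $y^*=y+t^\ell z$. For $P\in K[x,t]$ put $v(P)=\operatorname{ord}P(y^*,t)$. Then $v(\partial_ig)\ge\ell$ for all $i$.

**Step 2: a lattice of derivations.** A $K$-derivation $\delta$ of $\mathbb C$ acts on $\mathcal O$ coefficientwise and does not decrease order. Also $\delta(P(y^*,t))=\delta y^*\cdot\nabla P(y^*,t)$. Let $\Lambda\subset\mathcal O^n$ be the $\mathcal O$-module spanned by all the vectors $\delta y^*$. Then
$$\operatorname{ord}\big(\xi\cdot\nabla P(y^*,t)\big)\ge v(P)\qquad(\xi\in\Lambda).\tag{3}$$
The derivations $\partial/\partial z_i$ show that $t^\ell\mathcal O^n\subset\Lambda$.

Apply Gaussian elimination, always pivoting on an entry of least order. After permuting the variables, $\Lambda$ has a basis $t^{w_i}\xi_i$ with $\xi_i\in e_i+\sum_{j<i}\mathcal Oe_j$, where the $e_i$ are the standard basis vectors. The $\xi_i$ form a basis of $\mathcal O^n$, so $0\le w_i\le\ell$.

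Write $a=\sum_{j<k}a_jt^j$ and $K_j=K(a_0,\dots,a_{j-1})$. Let $\delta$ run over the $K_j(z)$-derivations of $\mathbb C$. The vectors $\delta a_j$ form a space of dimension $\operatorname{trdeg}(K_{j+1}/K_j)$, and
$$\delta y^*=t^j\,\delta a_j+\text{terms of higher order}.$$
The $t^j$-coefficients of the elements of $\Lambda\cap t^j\mathcal O^n$ form a space of dimension $\#\{i:w_i\le j\}$. Hence $\operatorname{trdeg}(K_{j+1}/K_j)\le\#\{i:w_i\le j\}$. Summing over $0\le j<k$ gives
$$nk-\operatorname{trdeg}_KK(a)\ge\sum_i\min(\lceil w_i\rceil,k).\tag{4}$$

**Step 3: a Bézout inequality.** We claim that
$$\prod_iw_i\ge\Big(\frac\ell{d-1}\Big)^n.\tag{5}$$

If $P$ does not involve $x_1,\dots,x_{i-1}$, then (3) gives $v(P)\le w_i+v(\partial_iP)$. Now let $P\ne0$ be arbitrary, with lexicographically leading term $c(t)x^\beta$. Differentiate $\beta_1$ times in $x_1$, then $\beta_2$ times in $x_2$, and so on. This yields
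$$v(P)\le\langle\beta,w\rangle+\operatorname{ord}c .$$
Consequently, for $X>0$, the monomials $x^\beta t^j$ with $\langle\beta,w\rangle+j<X$ are linearly independent modulo the ideal $I_X=\{P:v(P)\ge X\}$.

Put $G_i=\partial_ig$. The top-degree forms of the $G_i(x,0)$ are a regular sequence of forms of degree $d-1$. So $K[x]$ is generated by $(d-1)^n$ elements as a module over $K[G_1(x,0),\dots,G_n(x,0)]$. Since $t$ is nilpotent modulo $I_X$, the same elements generate $K[x,t]/I_X$ over $K[G_1,\dots,G_n,t]$. Moreover $G^\beta t^j\in I_X$ when $\ell|\beta|+j\ge X$. Therefore
$$\#\{(\beta,j):\langle\beta,w\rangle+j<X\}\le(d-1)^n\,\#\{(\beta,j):\ell|\beta|+j<X\}.$$
The right side is finite, so every $w_i>0$. Letting $X\to\infty$ proves (5).

**Step 4: convexity.** Since every $w_i>0$, the right side of (4) is at least $n$. Put
$$w_0=\frac\ell{d-1},\qquad\nu=\min\Big(w_0,\ \frac k{1+\log(d-1)}\Big).$$
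For $0<w\le\ell$, the number $1+\log(w/w_0)$ is at most $w/w_0$ and at most $1+\log(d-1)$. Hence
$$\min(w,k)\ge\nu\,\big(1+\log(w/w_0)\big).$$
By (5), $\sum_i\log(w_i/w_0)\ge0$. So the right side of (4) is at least $n\nu$. Let $\ell\to m-k$. ∎

## 5. Proof of Theorem A

Put $n'=n-s$. By Bertini's theorem, after a linear change of variables we may write $x=(x',x'')\in\mathbb A^{n'}\times\mathbb A^s$ so that $f_d(x',0)$ has no critical point other than $0$. This change affects only finitely many primes.

### 5.1. A fixed exponent $m\ge2$

Take $k=\lceil m(1+\log(d-1))/D\rceil$. Then $1\le k\le\lceil m/2\rceil<m$, and the maximum in Proposition 4 is at least $\gamma_m$.

Let $\mathcal J$ be the scheme of triples $(u(t),x''(t),x'(t))$ of degree $<m$ with $u(0)$ invertible. Let $B$ be the scheme of triples $(u,x'',a)$ with $u,x''$ as before and $\deg a<k$. Define
$$\Psi:\mathcal J\to B\times\mathbb A^1,\qquad(u,x'',x')\mapsto\big((u,x'',x'\bmod t^k),\ \Phi\big),$$
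where $\Phi$ is the coefficient of $t^{m-1}$ in $u(t)f(x'(t),x''(t))$.

Let $W\subset B(\mathbb C)$ be the set of triples for which $a$ is stationary for $g=u(t)f(x',x''(t))$. By base change and the comparison theorem, $W$ is the set of $\beta$ such that some étale sheaf $\mathcal H^i=R^i\Psi_!\mathbb Q_2$ is non-constant on $\{\beta\}\times\mathbb A^1$. It is constructible, by generic topological triviality. It is invariant under $\operatorname{Aut}(\mathbb C)$, and hence defined over $\mathbb Q$.

Apply Proposition 4 with $K=\mathbb Q(u,x'')$. It shows that every fibre of $W$ over $(u,x'')$ has dimension at most $n'k-\lceil n'\gamma_m\rceil$. After spreading out, the same holds in all large characteristics. So each fibre has $O_m(p^{n'k-\lceil n'\gamma_m\rceil})$ points over $\mathbb F_p$.

Partition $B\setminus W$ into finitely many locally closed pieces $Z$, spread out over some $\mathbb Z[1/2N]$. Let $\mathrm{pr}:Z\times\mathbb A^1\to Z$ be the projection. Over $\mathbb C$ the sheaf $\mathcal H^i$ is constant on the fibres of $\mathrm{pr}$, so the map
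$$\mathrm{pr}^*\mathrm{pr}_*\mathcal H^i\to\mathcal H^i$$
is an isomorphism there [KS, Prop. 2.7.8]. Its kernel and cokernel are constructible, by Deligne's finiteness theorem. They are therefore supported over finitely many primes.

For all other $p$ and all $\beta\in Z(\mathbb F_p)$, the trace formula shows that $\#\Psi^{-1}(\beta,c)(\mathbb F_p)$ is independent of $c\in\mathbb F_p$. The sum of $\mathbf e(\Phi/p)$ over the points above $\beta$ is then zero. Only $W$ contributes, and we conclude that
$$\Big|\int_{\mathbb F_p[[t]]^n}\psi(\lambda f(x))\,dx\Big|\le C_m\,p^{-\lceil n'\gamma_m\rceil}\qquad(p>p_0(m)).$$
This holds for every $\lambda$ of order $1-m$ and every additive character $\psi$ that is trivial on $t\mathbb F_p[[t]]$ but not on $\mathbb F_p[[t]]$.

We now use the transfer principle for bounds [CGH, Theorem 3.1]. Let $H$ be a motivic exponential function and $G$ a motivic function. The principle states that, in large residue characteristic, if $|H|\le|G|$ for all $\psi$ over one local field, then $|H|\le N|G|$ over every local field with the same residue field. The constant $N$ does not depend on the field. The integral above is a motivic exponential function of $\lambda$, so
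$$|S_f(u/p^m)|\le C_m\,p^{-n'\gamma_m}\qquad(p>p_0(m),\ p\nmid u).\tag{6}$$

### 5.2. Uniformity in $m$

For large $p$, the critical values $c$ of $f$ that lie in $\mathbb Z_p$ are distinct modulo $p$. At every critical point of $f$ in $\mathbb F_p^n$, the value of $f$ is the reduction of one of them. By Hensel's lemma, for $m\ge2$,
$$S_f(u/p^m)=\sum_c\mathbf e(uc/p^m)\,S_c(u,m),$$
where
$$S_c(u,m)=p^{-mn}\sum_{\substack{x\bmod p^m\\ f(x)\equiv c\ (p)}}\mathbf e\Big(\frac{u(f(x)-c)}{p^m}\Big).$$

Apply the formulas of Igusa and Denef [De, Prop. 1.4.4, Theorems 3.3 and 3.4] to resolutions of the finitely many hypersurfaces $f=c$. They give an integer $m_0$ and finitely many pairs $(N_i,\nu_i)$ of positive integers, all independent of $p$, such that for large $p$:

1. $S_c(u,m)$ depends only on $u\bmod p$;
2. $Q(T)\sum_{m\ge2}S_c(u,m)T^m$ is a polynomial of degree at most $m_0$, where $Q=\prod_i(1-p^{-\nu_i}T^{N_i})$.

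By property 1, $S_c(u,m)$ is the average of $\mathbf e(-u'c/p^m)S_f(u'/p^m)$ over $u'\equiv u\bmod p$. So $S_c$ also satisfies (6).

Put $\sigma=n'/D$ and $\omega=n'/(d-1)$. Factor $Q=Q_+Q_-$, where $Q_+$ contains exactly the factors with $\nu_i/N_i\ge\sigma$. Write
$$Q_+(T)\sum_{m\ge2}S_c(u,m)T^m=\sum_mr_mT^m.$$
The coefficient of $T^j$ in $Q_+$ is $O(p^{-\sigma j})$. Hence, after enlarging the constants,
$$|r_m|\le C_m\,p^{\omega-\sigma m}\qquad(p>p_0(m)).\tag{7}$$

**Claim.** *For all large $p$, $r_m=0$ for every $m>m_0$.*

This is clear if $Q_-=1$. Otherwise let $L=\deg Q_-$, and let $\beta<\sigma$ be the largest ratio $\nu_i/N_i$ occurring in $Q_-$. After division by its leading coefficient, $Q_-(p^\beta T)$ has coefficients bounded independently of $p$. By property 2, for $m>m_0$ the term $p^{\beta m}r_m$ is thus a linear combination, with bounded coefficients, of the next $L$ such terms. Iterating and using (7), we get for every $M\ge m_0+L$
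$$|r_m|\le C'_M\,p^{\omega-(\sigma-\beta)M}\qquad(m_0<m\le m_0+L,\ \ p>p'_0(M)).$$

In this range of $m$, the number $p^Br_m$ is a cyclotomic integer, for some $B$ independent of $p$. Its Galois conjugates arise by changing $u$, so they satisfy the same bound. Fix $M$ with $(\sigma-\beta)M\ge B+\omega+1$. For large $p$, all conjugates of $p^Br_m$ then have modulus less than $1$, so $r_m=0$. The recurrence given by $Q_-$ propagates this to all $m>m_0$, proving the claim.

Thus $\sum_mS_c(u,m)T^m=Q_+^{-1}\sum_{m\le m_0}r_mT^m$. The coefficient of $T^j$ in $Q_+^{-1}$ is at most $(j+1)^Cp^{-\sigma j}$. Using (7) for $m\le m_0$, we obtain
$$|S_f(u/p^m)|\le Cm^Cp^{\omega-\sigma m}\qquad(p>C,\ m\ge2).$$
This is the required bound whenever $\gamma_m>1$. The finitely many $m$ with $\gamma_m=1$ are covered by (6). ∎

## 6. Proof of Theorem B

A germ with Milnor number $\mu$ is right equivalent to its $(\mu+1)$-jet. The jets with Milnor number $\mu$ form a locally closed algebraic set, and two points in a connected component of this set are joined by a chain of algebraic curves. So we may assume that the family is a polynomial $F(x,z)$ in $x$, with $z$ ranging over a smooth connected algebraic curve $Z$.

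Fix $m\ge1$. For $b\in\mathbb C[t]^n$ of degree $\le m$, let $\Phi(b,z)$ be the coefficient of $t^m$ in $F(b(t),z)$. Let $\pi(b,z)=z$, and put
$$Y^0=\{(b,z):\ b(0)=0,\ \Phi(b,z)\ne0\}.$$

**Step 1: the sheaves $R^i\pi_!\mathbb Q_{Y^0}$ are local systems.** We work over a small coordinate disc $U\subset Z$. For small $\rho$, constancy of $\mu$ implies that $0$ is the only critical point of $F(\cdot,z)$ in $|x|\le2\rho$, for all $z\in\overline U$. By the theorem of Lê and Saito [LS], $|\partial_zF|/|\nabla F|\to0$ at every point of $\{0\}\times Z$. So
$$\eta=-\partial_zF\ \overline{\nabla F}/|\nabla F|^2$$
extends continuously by zero across $x=0$, and $\nabla F\cdot\eta+\partial_zF=0$. Shrinking $\rho$ and then $U$, we may assume $|\eta|\le1$ and $C_0\operatorname{diam}U\le\rho$.

Let $Y_\rho=\{(b,z):|b(0)|<\rho,\ z\in U,\ \Phi\ne0\}$, and define $Y_{2\rho}$ similarly. Fix a disc $U'\subset U$ with centre $z_0$. A prime will denote the part of a space lying over $U'$.

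When $b(0)\ne0$, the function $\Phi$ is affine and non-constant in the top coefficient of $b$. So $(b(0),z,\Phi)$ makes $Y_\rho\setminus Y^0$ a bundle of affine spaces over $\{0<|x|<\rho\}\times U\times\mathbb C^*$. The same holds for $2\rho$. This has two consequences.

- The map $Y_\rho\setminus Y^0\to U$ satisfies the hypothesis of Lemma 2.
- By excision, $H_*(Y_{2\rho},Y_\rho)=H_*(Y'_{2\rho},Y'_\rho)=0$. Hence
$$H_*(Y_\rho,Y'_\rho)\to H_*(Y_{2\rho},Y'_{2\rho})\tag{8}$$
is an isomorphism.

We show that (8) is also zero. Let $(V,V')$ be a relatively compact open pair in $(Y_\rho,Y'_\rho)$. Choose $r_0$ such that $|b(t)|<\rho$ for $|t|\le r_0$ and $(b,z)\in\overline V$. Let $r<r_0/2$, and let $h\mapsto\hat h$ retract $E_r$ radially onto its ball of radius $\rho$. Put
$$\zeta(t)=z+\theta(z_0-z)\chi_r(t),\qquad\xi=\eta(b+\hat h,\zeta)\in E_r,$$
$$A=(z_0-z)\,\mathcal C\xi|_{\mathcal A_r},\qquad x=b+\theta(z_0-z)\,\mathcal C\xi .$$
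Let $q$ be the pair consisting of the $m$-jet of $x$ at $0$ and the point $\zeta(0)$. By (1), $\|A\|\le\rho$, and $|x|<2\rho$ on $|t|\le r_0$.

If $h=\theta A$, then $\hat h=h$ and
$$\bar\partial\,[F(x(t),\zeta(t))]=\theta(z_0-z)\,(\nabla F\cdot\eta+\partial_zF)\,\bar\partial\chi_r=0 .$$
Cauchy's formula on $|t|=r_0$, together with (1), gives $\Phi(q)=\Phi(b,z)+O(r)$. This is nonzero for small $r$, so $q\in Y_{2\rho}$. If $z\in U'$ or $\theta=1$, then $\zeta(0)\in U'$, so $q\in Y'_{2\rho}$. Lemma 1 now shows that (8) is zero.

Therefore $H_*(Y_\rho,Y'_\rho)=0$. By Lemma 2, the sheaves $R^i\pi_!\mathbb Q$ are constant for both $Y_\rho$ and $Y_\rho\setminus Y^0$. The long exact sequence completes Step 1.

**Step 2: contact loci.** By Saito's theory [Sa1], the local systems $R^i\pi_!\mathbb Q_{Y^0}$ underlie variations of mixed Hodge structure with fibres $H_c^i(Y^0_z)$. So the Hodge–Deligne polynomial $[Y_z^0]$ is independent of $z$.

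Let $0<j<m$, and consider the $m$-jets $b$ with $b(0)=0$ and $F(b(t),z)=c\,t^j+\cdots$, where $c\ne0$. The substitution $t\mapsto t+\epsilon t^{m-j+1}$ preserves this set, fixes $c$, and adds $j\epsilon c$ to $\Phi$. So the set is the product of $\mathbb A^1$ with its subset $\{\Phi=0\}$. Writing $\mathbb L=[\mathbb A^1]$ and $f_z=F(\cdot,z)$, we get
$$[Y^0_z]=[\mathcal X_m(f_z)]+(1-\mathbb L^{-1})\sum_{0<j<m}\mathbb L^{n(m-j)}[\mathcal X_j(f_z)].$$
Induction on $m$ finishes the proof. ∎

## 7. Proof of Theorem C

We use two known properties of the minimal exponent of a holomorphic germ.

- **Thom–Sebastiani** [Sa2]: $\alpha(f(x)+g(y))=\alpha(f)+\alpha(g)$.
- **Restriction** ([MP], and [SY] for complex manifolds): $\alpha(G)\ge\alpha(G|_H)$ for every smooth subgerm $H$ on which $G$ is not identically zero.

**A single phase.** Let $G$ be real analytic with $G(0)=0$, and put $I_\phi(\lambda)=\int e^{i\lambda G}\phi$. We recall why
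$$I_\phi(\lambda)=O(\lambda^{-\beta})\quad\text{for all }\beta<\alpha(G)\tag{9}$$
when $\phi$ is supported in a fixed small neighbourhood of $0$.

The integral has an asymptotic expansion in terms $\lambda^{-\beta}(\log\lambda)^j$. The exponents lie in finitely many arithmetic progressions independent of $\phi$ [AGV, Ch. 6]. The expansion can be differentiated termwise, since $I_\phi'=iI_{G\phi}$.

Write the Bernstein equation as $P(\sigma)G^{\sigma+1}=(\sigma+1)\tilde b(\sigma)G^\sigma$, and put $\vartheta=\lambda\partial_\lambda$. Expanding the exponential and using $P(-1)1=0$ gives
$$P(\vartheta-1)e^{i\lambda G}=i\lambda\,\tilde b(\vartheta)e^{i\lambda G}.$$
Integration by parts turns this into $i\lambda\,\tilde b(\vartheta)I_\phi=\sum_j\vartheta^jI_{\phi_j}$ for certain test functions $\phi_j$. Let $\beta_0$ be the least exponent occurring for any $\phi$. Comparing leading terms gives $\tilde b(-\beta_0)=0$. Hence $\beta_0\ge\alpha(G)$, which proves (9).

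**A family.** Let $I(\lambda,u)=\int e^{i\lambda F(x,u)}\varphi(x)\,dx$. For $k\ge1$ put
$$G(x_1,\dots,x_k,y_1,\dots,y_k,u)=\sum_{j=1}^k\big(F(x_j,u)-F(y_j,u)\big).$$
Restriction to $u=0$ and the Thom–Sebastiani formula give $\alpha(G)\ge2k\alpha(f)$.

Take $V$ and $U$ small, and let $\omega\ge0$ be a cutoff with small support, equal to $1$ near $\overline U$. Applying (9) to $G$ gives
$$\int|I(\lambda,u)|^{2k}\omega(u)\,du=O(\lambda^{1-2k\alpha(f)}).$$
We also have $|\nabla_uI|=O(\lambda)$. If $|I(\lambda,u_0)|=\delta$ with $u_0\in U$, then $|I|\ge\delta/2$ on a ball of radius comparable to $\delta/\lambda$. Thus $\delta^{2k+N}\lambda^{-N}=O(\lambda^{1-2k\alpha(f)})$, that is,
$$\delta=O\big(\lambda^{-(2k\alpha(f)-N-1)/(2k+N)}\big).$$
Taking $k$ large proves the real case.

For holomorphic $f$, the complexification of $\operatorname{Re}f$ is $\frac12(f(x)+\bar f(y))$, which has minimal exponent $2\alpha(f)$. Apply the real case with $\arg\lambda$ as an extra parameter, and use compactness of the circle. ∎
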